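# Spectrality holds for smooth Hamiltonians and fails in finite smoothness

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every spectral invariant, with field coefficients, of every smooth Hamiltonian on a closed symplectic manifold is the action of a capped periodic orbit. No rationality or nondegeneracy is assumed. This answers a question of Oh and of Oh–Fukaya. For every finite $k$ we also construct a $C^k$ Hamiltonian with a spectral invariant outside its action spectrum. A key step in the smooth case is that every smooth closed one-form on a closed manifold is exact near its zero set.

## 1. Introduction

Let $(M,\omega)$ be a closed symplectic manifold. Its period group $G=\omega(\pi_2(M))\subset\mathbb R$ is finitely generated; let $r$ be its rank. A Hamiltonian $H:S^1\times M\to\mathbb R$ has an action functional on capped loops,
$$\mathcal A_H(x,v)=\int_0^1H(t,x(t))\,dt-\int_{D^2}v^*\omega .$$
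Its critical points are the capped contractible 1-periodic orbits, and its critical values form the action spectrum $\operatorname{Spec}(H)$. Floer theory assigns a minimax value $\rho(H;a)$ to each nonzero quantum homology class $a$. The *spectrality axiom* asserts that
$$\rho(H;a)\in\operatorname{Spec}(H).$$

**Previous results.** Spectrality was proved by Schwarz [Sc] for aspherical manifolds and by Oh [O1] when $G$ is discrete. For arbitrary $G$ and *nondegenerate* $H$, it was proved by Oh [O2] on strongly semipositive manifolds and by Usher [U1] in general.

For degenerate $H$, the invariant is defined as a limit. When $r\ge2$ the spectrum is dense and, for smooth $H$, not closed, so spectrality does not pass to the limit. Oh [O2, §1] posed the problem of proving spectrality in this case or finding a counterexample, and suspected that it fails. The problem is Question 2.3 of the survey by Oh and Fukaya [OF]. To my knowledge it has remained open.

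**New results.** Coefficients lie in a field throughout. Write $\Lambda$ for the Novikov field and $\nu$ for its valuation. Let $\beta_1(H)\ge\beta_2(H)\ge\cdots$ be the finite bar lengths of $H$, so that $\beta_1$ is the boundary depth.

**Theorem A.** *Let $(M,\omega)$ be any closed symplectic manifold. Let $H$ be smooth, or just $C^k$ with $k\ge r\dim M+2$.*

1. *For every nonzero $a\in QH(M)$ we have $\rho(H;a)\in\operatorname{Spec}(H)$. If $a$ is homogeneous of Conley–Zehnder degree $j$, then $\rho(H;a)$ is the action of a capped orbit whose mean index is within $\frac12\dim M$ of $j$.*
2. *$QH(M)$ has a $\Lambda$-basis $(a_i)$ with $\rho(H;\sum\lambda_ia_i)=\max_i(\rho(H;a_i)-\nu(\lambda_i))$.*
3. *Every nonzero $\beta_i(H)$ is a difference of two elements of $\operatorname{Spec}(H)$.*

For discrete $G$, Oh's argument works for $C^2$ Hamiltonians. In general no fixed finite regularity suffices.

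**Theorem B.** *For every $k\ge2$ there are a closed symplectic manifold $M=(S^2)^6\times T^{2d}$ with $r=3$, a nonzero homogeneous class $a\in QH(M)$, and a $C^k$ Hamiltonian $H$ such that $\rho(H;a)\notin\operatorname{Spec}(H)$.*

Smoothness enters Theorem A through the following global form of Sard's theorem. It was known when the cohomology class is integral or the zero set is a Euclidean neighbourhood retract; see [FKLZ, FS].

**Theorem C.** *Every smooth closed one-form on a closed manifold is exact on a neighbourhood of its zero set.*

**Method.** A version of Theorem C lets us cap all contractible periodic orbits of $H$ continuously (§3). With these cappings, the low-energy parts of the Floer differentials and continuation maps of perturbations of $H$ do not involve the Novikov variable. After short bars are cancelled, these complexes converge to a finite complex whose generators have actions in $\operatorname{Spec}(H)$ (§§4–5). For Theorem B, we push the orbit carrying a spectral invariant to infinity in the space of cappings (§6).

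Several ingredients have precedents. The cancellation procedure is a form of the Usher–Zhang normal form [UZ]. Finite models for Hamiltonians with isolated fixed points appear in Shelukhin [Sh]. Lemma 5.1 is a standard crossing-energy argument; compare [GG]. Section 3 uses Yomdin's theorem [Y], and is related to the box-dimension bounds of Feng and Xiong [FX] for multi-rotation orbits. The counterexample draws on Whitney's example [W] and on the phenomenon behind Katznelson's nowhere dense $\alpha\beta$-sets [K].

## 2. Conventions and input from Floer theory

Let $\mathcal L$ be the space of continuous contractible loops in $M$. Identify two cappings of a loop when $[\omega]$ vanishes on the sphere they form. This gives a principal $G$-cover $\widetilde{\mathcal L}\to\mathcal L$, where $G$ has the discrete topology. We write the deck action as $\bar x\mapsto T^g\bar x$, so that $\mathcal A_H(T^g\bar x)=\mathcal A_H(\bar x)-g$. Let $\mathcal P(H)\subset\mathcal L$ be the compact set of contractible 1-periodic orbits.

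For a field $\mathbb K$, let $\Lambda$ consist of the series $\sum_{g\in G}c_gT^g$ over $\mathbb K$ with only finitely many exponents below any given bound. The valuation $\nu$ is the least exponent. Put $QH(M)=H_*(M;\mathbb K)\otimes\Lambda$. The Conley–Zehnder index grades nondegenerate capped orbits by $\mathbb Z/2N_0$, where $N_0\mathbb Z=c_1(\ker\omega|_{\pi_2})$. Each $T^g$ has even degree.

We use the following standard facts. For the constructions see [HS, O1] in the semipositive case, [P] over $\mathbb Q$, and [BX] over any field. For the filtered estimates see also [U2, UZ].

**(F1)** For smooth nondegenerate $K$, and $J$ in a dense set of loops of compatible almost complex structures, there is a Floer complex $CF(K,J)$ over $\Lambda$. Any choice of one capping for each element of $\mathcal P(K)$ is a basis. The differential strictly lowers action, and the homology is identified with $QH(M)$.

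**(F2)** Given two such pairs and $\delta>\|K-K'\|_{C^0}$, there are continuation maps in both directions that induce the identity on $QH(M)$ and raise action by at most $\delta$. Both compositions are chain homotopic to the identity through homotopies raising action by at most $2\delta$. The continuation data can be taken arbitrarily close to the linear interpolation of the Hamiltonians and a short path of almost complex structures.

**(F3)** If $\bar y$ occurs in the image of $\bar x$ under the differential or a continuation map, then $\bar x$ and $\bar y$ are joined by a solution of the corresponding Floer equation, possibly broken and with sphere bubbles. Its total energy is at most the action of $\bar x$ minus that of $\bar y$, plus $\delta$ in the continuation case.

For virtual constructions, (F3) says only that an empty compactified moduli space contributes zero.

The number $\rho(K;a)$ is the infimum of the action levels of cycles representing $a$. By (F2) it is 1-Lipschitz in $K$, so it extends to all continuous Hamiltonians. We put $\beta_i=0$ when there are fewer than $i$ finite bars. The stability theorem of [UZ] says that $\beta_i$ differs by at most $2\delta$ on complexes related by maps and homotopies as in (F2). Thus $\beta_i$ also extends continuously.

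In [O1, U1], cappings are identified only when both $\omega$ and $c_1$ agree. The degree $j$ part of that complex maps isomorphically onto the degree $j\bmod 2N_0$ part of ours, respecting action and differential. In either convention, the invariant of a class is the maximum of the invariants of its homogeneous components. Hence Theorems A(1) and B hold in both conventions.

## 3. Closed one-forms near their zeros

We use Yomdin's quantitative Sard theorem [Y]:

> If $f$ is $C^k$ near a closed ball $B\subset\mathbb R^d$, then the critical values of $f$ on $B$ can be covered by $O(\varepsilon^{-d/k})$ intervals of length $\varepsilon$, as $\varepsilon\to0$.

**Proposition 3.1.** *Let $G\subset\mathbb R$ be a finitely generated group of rank $r$, and let $\widetilde N\to N$ be a principal $G$-cover of a $d$-manifold. Let $f:\widetilde N\to\mathbb R$ be $C^k$, with $k>rd$ and $f(g\cdot p)=f(p)-g$. If $df$ vanishes on a compact set $Z\subset N$, then the cover has a continuous section over a neighbourhood of $Z$.*

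*Proof.* Cover $Z$ by finitely many closed coordinate balls $B_i$. Choose a section $s_i$ near each $B_i$ and put $f_i=f\circ s_i$. The function $f_{i'}-f_i$ is locally constant on the compact set $B_i\cap B_{i'}$. All these differences therefore take values in one finite set $E\subset G$.

For $j\ge1$, define a finite labelled graph $\mathcal G_j$. Its vertices are the pairs $(i,I)$, where $I$ is a closed dyadic interval of length $2^{-j}$, for which
$$Z_{i,I}=\{p\in Z\cap B_i:f_i(p)\in I\}$$
is nonempty. There is an edge from $(i,I)$ to $(i',I')$ with label $g\in E$ whenever $f_{i'}(p)-f_i(p)=g$ for some $p\in Z_{i,I}\cap Z_{i',I'}$. By Yomdin's theorem, the number of vertices is
$$n_j=O(2^{jd/k}).$$

Let $G_j\subset G$ be generated by the label sums of closed walks in $\mathcal G_j$. It is generated by the sums along closed walks of length at most $n_j$. Fix a norm $\|\cdot\|$ on $G\otimes\mathbb R\cong\mathbb R^r$. Each such generator $g$ satisfies
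$$\|g\|=O(n_j),\qquad |g|\le n_j2^{-j},\tag{3.1}$$
where $|g|$ is its absolute value as a real number. The first bound holds because $E$ is finite. For the second, let $p_l$ be a point defining the $l$-th edge and rearrange the cyclic sum:
$$g=\sum_l\big(f_{i_{l+1}}(p_l)-f_{i_l}(p_l)\big)=\sum_l\big(f_{i_l}(p_{l-1})-f_{i_l}(p_l)\big).$$
Each term on the right is a difference of two points of one dyadic interval.

Passing to parent intervals gives a label-preserving map $\mathcal G_{j+1}\to\mathcal G_j$. Thus $G_{j+1}\subset G_j$, and the real span of $G_j$ in $G\otimes\mathbb R$ is eventually a fixed subspace $V$.

Suppose that $s=\dim V\ge1$. Fix a basis of the rank $s$ lattice $V\cap G$, and let $e$ be its first element. For large $j$, choose independent generators $g_1,\dots,g_s\in G_j$ satisfying (3.1). Cramer's rule gives
$$\Delta e=c_1g_1+\dots+c_sg_s$$
with integers $\Delta\ne0$ and $c_l=O(n_j^{s-1})$. Reading this as an identity between real numbers gives
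$$|e|=O(n_j^s2^{-j})=O(2^{j(rd/k-1)})\longrightarrow0.$$
This is impossible, since $e$ is a fixed nonzero real number. Hence $G_j=0$ for large $j$.

For such a $j$ there are elements $c_{i,I}\in G$ such that the label of every edge from $(i,I)$ to $(i',I')$ is $c_{i',I'}-c_{i,I}$. The functions $f_i-c_{i,I}$ then agree on overlaps of the sets $Z_{i,I}$. Since $f$ is injective on each fibre, so do the sections $c_{i,I}\cdot s_i$. The $Z_{i,I}$ form a finite closed cover of $Z$, so these sections glue continuously. Finally, a section of a covering over a compact subset of a metric space extends to a neighbourhood. ∎

Theorem C follows by taking the cover associated with the period homomorphism of the form. A primitive on that cover, composed with the section, is a primitive near the zero set.

**Corollary 3.2.** *For $H$ as in Theorem A, the cover $\widetilde{\mathcal L}\to\mathcal L$ has a continuous section $\varsigma$ over an open neighbourhood $\mathcal U$ of $\mathcal P(H)$.*

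*Proof.* We may assume $r\ge1$. Let $\phi^t$ be the flow of $H$, and let $Z=\{x(0):x\in\mathcal P(H)\}$. For $p$ in a small neighbourhood $N$ of $Z$, let $c_p:[0,1]\to M$ be the short geodesic from $p$ to $(\phi^1)^{-1}(p)$. Then
$$\gamma_p(t)=\phi^t(c_p(t))$$
is a contractible loop. For $p\in Z$ it is the orbit through $p$.

Pull the cover back by $p\mapsto\gamma_p$, and let $f$ be the action on this pullback. The first variation formula reads
$$df_p(v)=\pm\int_0^1\omega(\dot\gamma_p-X_H,\partial_v\gamma_p)\,dt.$$
It shows that $f$ is $C^{k-1}$ and that $df=0$ on $Z$. Since $k-1>r\dim M$, Proposition 3.1 gives a section over $Z\cong\mathcal P(H)$. Extend it to a neighbourhood in $\mathcal L$. ∎

## 4. Limits of filtered complexes

A *weighted space* is a $\Lambda$-vector space with a finite homogeneous basis and a real weight $w(x)$ for each basis element $x$. Its level function is
$$\ell\Big(\sum c_{g,x}T^gx\Big)=\max\{w(x)-g:c_{g,x}\neq0\}.$$
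For a linear map $A$ between weighted spaces, let $A_0$ be obtained by keeping only the $T^0$-coefficient of each matrix entry. Put
$$|A|=\sup_{v\ne0}\big(\ell(Av)-\ell(v)\big),\qquad [A]=|A-A_0|.$$
Thus $|A|$ is the maximum of $w(y)-\nu(A_{yx})-w(x)$ over the matrix entries, and $|A_0|\le|A|$. Each of these two quantities is, for a sum, at most its maximum over the summands. Since $AB-A_0B_0=(A-A_0)B+A_0(B-B_0)$, we also have
$$|AB|\le|A|+|B|,\qquad [AB]\le\max([A]+|B|,\ |A|+[B]).\tag{4.1}$$
If $|R|<0$, then $1+R$ preserves levels and is therefore invertible.

A *weighted complex* is a weighted space with a differential of degree $-1$ such that $|\partial|<0$. We write $\rho_C(a)$ for the infimum of $\ell$ over the cycles representing $a\in H(C)$.

**Lemma 4.1 (cancellation).** *Let $C$ be a weighted complex with $\partial\ne0$, and put $\tau=-|\partial|$. There is a weighted complex $(C',\partial')$ whose basis is obtained by deleting two elements $x,y$, with $\tau\in w(x)-w(y)+G$. There are also chain maps $i:C'\to C$ and $p:C\to C'$, and a homotopy $h$, such that*
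$$pi=1,\quad 1-ip=\partial h+h\partial,\quad |i|,|p|\le0,\quad |h|=\tau,\quad |\partial'|\le-\tau.$$
*If moreover $[\partial]\le-\varepsilon$ and $\tau<\varepsilon$, then $[\partial']\le-\varepsilon$ and $[i],[p]\le\tau-\varepsilon$.*

*Proof.* Choose an entry $u=\partial_{yx}$ realizing $|\partial|$. By parity, $x\neq y$. Set $h(y)=u^{-1}x$, and set $h=0$ on the other basis elements. Then $h$ has degree one, $|h|=\tau$, $h^2=0$ and $h\partial h=h$. So $\partial h+h\partial$ is a projection onto the subcomplex $A=\Lambda x\oplus\Lambda\partial x$.

Let $C'$ be spanned by the remaining basis elements, with coordinate inclusion $\iota$ and coordinate projection $q$. Then $C=C'\oplus A$. Put
$$p=q(1-\partial h),\qquad i=(1-h\partial)\iota,\qquad \partial'=q(\partial-\partial h\partial)\iota.$$
Here $p$ is the projection along $A$, and $\partial'$ is the differential of $C/A$. The map $i$ is induced on $C/A$ by $1-\partial h-h\partial$. The first set of assertions follows.

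Under the additional hypothesis, the leading term of $u$ is a constant $u_0\ne0$, and $\nu(u-u_0)\ge\varepsilon-\tau$. Hence $\nu(u^{-1}-u_0^{-1})\ge\varepsilon-\tau$, which gives $[h]\le2\tau-\varepsilon$. By (4.1), we get $[\partial h],[h\partial]\le\tau-\varepsilon$ and $[\partial h\partial]\le-\varepsilon$. ∎

The three projections $ip$, $h\partial$ and $\partial h$ do not raise levels. Each cancellation therefore splits off, orthogonally, a bar $x\mapsto\partial x$ of length $\tau$. Repeating until the differential vanishes lists the finite bar lengths of $C$ in nondecreasing order.

Suppose we stop earlier, having cancelled only bars of length at most $\eta$. The composite maps $I,P$ and the homotopy $h=h_1+i_1h_2p_1+\cdots$ satisfy
$$PI=1,\quad 1-IP=\partial h+h\partial,\quad |I|,|P|\le0,\quad |h|\le\eta.\tag{4.2}$$
In particular, spectral numbers are unchanged. If $[\partial]\le-\varepsilon$ and $\eta\le\varepsilon/2$, then (4.1) gives
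$$[I],[P]\le-\varepsilon/2,\tag{4.3}$$
however many bars were cancelled.

**Proposition 4.2 (finite limit).** *Let $C_n$ be weighted complexes whose homologies are identified with a fixed space $Q$. Let $\varepsilon>0$ and $0<\delta_n\to0$. For $n\ne m$, let $\Phi_{nm}:C_n\to C_m$ be degree-preserving chain maps inducing the identity on $Q$. Assume that*
$$[\partial_n]\le-\varepsilon,\qquad[\Phi_{nm}]\le-\varepsilon,\qquad|\Phi_{nm}|\le\delta_n+\delta_m,$$
*and that $\Phi_{mn}\Phi_{nm}-1=\partial k+k\partial$ for some $k$ with $|k|\le2(\delta_n+\delta_m)$.*

*Then, after passing to a subsequence, there is a weighted complex $D$ with $H(D)=Q$ such that:*

1. *$\rho_D(a)=\lim\rho_{C_n}(a)$ for every $a\neq0$.*
2. *$\beta_i(D)=\lim\beta_i(C_n)$ whenever this limit exceeds $\varepsilon$.*
3. *For every basis element $e$ of $D$, there are basis elements $x_n$ of $C_n$ of the same degree with $w(x_n)\to w(e)$.*
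4. *If all $\partial_n$ vanish, then so does the differential of $D$, and every limit of a sequence of weights of the $C_n$ is a weight of $D$.*

*Proof.* **Step 1: a common gap in the bar lengths.** We may assume $\delta_n<\varepsilon/16$ for all $n$. For $n>1$, cancel all bars of $C_n$ shorter than $\varepsilon/4$. The remaining differential satisfies $|\partial|\le-\varepsilon/4$. Hence
$$R=P\Phi_{1n}\Phi_{n1}I-1=\partial(PkI)+(PkI)\partial$$
satisfies $|R|<0$, and $\Phi_{n1}I$ is injective. So $C_n$ has at most $N=\dim C_1$ bars of length at least $\varepsilon/4$.

Choose $N+1$ disjoint open intervals in $(\varepsilon/4,\varepsilon/2)$. After passing to a subsequence, one of them, say $(\eta,\eta+\kappa)$, contains no bar length of any $C_n$. Let $D_n$ result from cancelling the bars of length at most $\eta$, with associated maps $I_n,P_n$. Then (4.2) and (4.3) hold, and
$$|\partial_{D_n}|\le-\eta-\kappa.$$

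**Step 2: the reduced complexes are isomorphic.** Pass to a further subsequence so that the numbers $\sigma_n=\delta_n+\delta_{n+1}$ have sum $\sigma<\kappa/2$. Put
$$\varphi_n=P_{n+1}\Phi_{n,n+1}I_n,\qquad\psi_n=P_n\Phi_{n+1,n}I_{n+1}.$$
By (4.2), we have $\psi_n\varphi_n-1=\partial k'+k'\partial$ with $|k'|\le\eta+2\sigma_n$. Therefore
$$|\psi_n\varphi_n-1|\le2\sigma_n-\kappa<0.$$
The same holds for $\varphi_n\psi_n$, so both compositions preserve levels. It follows that $\varphi_n$ is a chain isomorphism that changes levels by at most $\sigma_n$ in either direction. By (4.1) and (4.3), also $[\varphi_n]\le\sigma_n-\varepsilon/2$.

**Step 3: the filtrations are defined over $\mathbb K$.** Let $\Theta_n=\varphi_{n-1}\cdots\varphi_1:D_1\to D_n$, and let $L_n=(\Theta_n)_0$. Then $\Theta_n$ changes levels by at most $\sigma$, and $[\Theta_n]\le\sigma-\varepsilon/2$. For $v\ne0$,
$$\ell((\Theta_n-L_n)v)\le\ell(v)+\sigma-\varepsilon/2<\ell(v)-\sigma\le\ell(\Theta_nv).$$
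Consequently
$$\ell_n(v):=\ell(\Theta_nv)=\ell(L_nv).$$
In particular, $L_n$ is an invertible degree-preserving matrix over $\mathbb K$.

Let $W_j$ be the $\mathbb K$-span of the degree $j$ basis elements of $D_1$. Because $L_n$ has entries in $\mathbb K$,
$$\ell_n\Big(\sum_{g,j}T^gv_{g,j}\Big)=\max_{g,j}\big(\ell_n(v_{g,j})-g\big),\qquad v_{g,j}\in W_j.\tag{4.4}$$
Moreover, $\ell_n(W_j\setminus0)$ is exactly the set of weights of the degree $j$ basis elements of $D_n$.

**Step 4: passage to the limit.** On nonzero vectors we have $|\ell_{n+1}-\ell_n|\le\sigma_n$. So $\ell_n$ converges uniformly to a function $\ell_\infty$, which also satisfies (4.4).

The sublevel sets of $\ell_\infty$ in $W_j$ are nested subspaces of a finite-dimensional space, so they form a finite flag. Choose a basis of each $W_j$ adapted to this flag, and give each basis vector $e$ the weight $\ell_\infty(e)$. By (4.4), the level function of this weighted basis is $\ell_\infty$.

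Let $D$ be $D_1$ with this new weighted basis and its original differential. It still satisfies $|\partial|\le-\eta-\kappa$. The chain isomorphisms $\Theta_n:D\to D_n$ induce the identity on $Q$ and change levels by $o(1)$. This proves (1), and by stability of bar lengths it proves (2). Uniform convergence on $W_j\setminus0$ shows that the sets of weights converge in each degree in the Hausdorff metric. This proves (3). It also proves (4), since in that case $D_n=C_n$. ∎

## 5. Proof of Theorem A

Take $\mathcal U$ and $\varsigma$ from Corollary 3.2. Let $H_n\to H$ in $C^2$ be any sequence of smooth nondegenerate Hamiltonians. Choose $J_n$ as in (F1), converging smoothly to a fixed $J$. Choose $\delta_n>\|H_n-H\|_{C^0}$ with $\delta_n\to0$.

Put $C_n=CF(H_n,J_n)$. Choose continuation maps $\Phi_{nm}$ as in (F2), with $\delta=\delta_n+\delta_m$, whose data converge to the constant data $(H,J)$ as $n,m\to\infty$.

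**Lemma 5.1.** *There is $\varepsilon_0>0$ such that the following hold for all large $n,m$. First, $\mathcal P(H_n)\subset\mathcal U$. Second, a configuration in (F3) for $\partial_n$ or $\Phi_{nm}$ with energy less than $\varepsilon_0$ has no nonconstant spheres, and each of its cylinders $u$ satisfies $u(s,\cdot)\in\mathcal U$ for all $s$.*

*Proof.* The first assertion follows from the Arzelà–Ascoli theorem. The energy of nonconstant holomorphic spheres has a positive lower bound that is uniform over almost complex structures near the compact family $\{J_t\}$. This excludes spheres when $\varepsilon_0$ is small.

Suppose the remaining assertion fails. Then there are solutions $u_i$, with data converging to $(H,J)$ and energies tending to zero, such that $u_i(s_i,\cdot)\notin\mathcal U$. Translate so that $s_i=0$. The gradients are locally uniformly bounded, since otherwise rescaling would produce a nonconstant holomorphic sphere of zero energy. Elliptic estimates give a subsequence converging in $C^1_{\rm loc}$ to a solution for $(H,J)$ of zero energy. Thus $u_i(0,\cdot)$ converges to an element of $\mathcal P(H)\subset\mathcal U$, a contradiction. ∎

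Discard finitely many $n$. Give $C_n$ the basis $\{\varsigma(x):x\in\mathcal P(H_n)\}$, with weights $w(x)=\mathcal A_{H_n}(\varsigma(x))$. Fix any $0<\varepsilon<\varepsilon_0/2$, and discard further terms so that $\delta_n<\varepsilon/2$.

Suppose that $T^g\varsigma(y)$ occurs in $\partial_n\varsigma(x)$ or $\Phi_{nm}\varsigma(x)$, and that $w(y)-g-w(x)>-\varepsilon$. By (F3), some configuration of energy less than $2\varepsilon$ joins these capped orbits. By Lemma 5.1 it traces a path in $\mathcal U$ and has no nonconstant spheres. The lift of this path starting at $\varsigma(x)$ ends at $\varsigma(y)$, so $g=0$. We have shown that
$$[\partial_n]\le-\varepsilon,\qquad[\Phi_{nm}]\le-\varepsilon.$$

Proposition 4.2 now gives a weighted complex $D$ with
$$H(D)=QH(M),\qquad \rho_D=\rho(H;\cdot),\qquad \beta_i(D)=\beta_i(H)\ \text{ if }\beta_i(H)>\varepsilon.$$

Let $e$ be a basis element of $D$, and take orbits $x_n$ as in Proposition 4.2(3). A subsequence converges in $C^1$ to some $x_e\in\mathcal P(H)$. Since $\varsigma$ is continuous,
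$$w(e)=\lim\mathcal A_{H_n}(\varsigma(x_n))=\mathcal A_H(\varsigma(x_e))\in\operatorname{Spec}(H).\tag{5.1}$$
The mean index is continuous, and it differs from the Conley–Zehnder index by at most $\frac12\dim M$. Hence, modulo $2N_0$, the mean index of $\varsigma(x_e)$ is within $\frac12\dim M$ of $\deg e$.

Now apply Lemma 4.1 to $D$ until the differential vanishes. The surviving basis elements $e_i$ give a basis $(a_i)$ of $QH(M)$ with
$$\rho\Big(H;\sum\lambda_ia_i\Big)=\max_i\big(w(e_i)-\nu(\lambda_i)\big).$$
This proves (2).

By (5.1), the right side is the action of a capped orbit $T^g\varsigma(x_{e_i})$. If the class is homogeneous, then $T^ge_i$ has its degree. Recapping by a sphere of zero area removes the ambiguity modulo $2N_0$ in the mean index. This proves (1).

Finally, each bar length of $D$ lies in $w(e)-w(e')+G$ for some basis elements $e,e'$. Since $\varepsilon$ can be arbitrarily small, (5.1) proves (3). ∎

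## 6. Proof of Theorem B

The auxiliary notation in this section is independent of §§3–5.

### 6.1. A deformation lemma

**Lemma 6.1.** *Let $H$ and $P$ be $C^2$ Hamiltonians. Suppose that $\int_0^1P(t,x(t))\,dt=0$ for all $\sigma\in[0,1]$ and all $x\in\mathcal P(H+\sigma P)$. Then $\rho(H+P;\cdot)=\rho(H;\cdot)$.*

*Proof.* Fix $\varepsilon>0$. By Arzelà–Ascoli, smooth $H',P'$ sufficiently $C^2$-close to $H,P$ satisfy $|\int P'(t,x(t))\,dt|<\varepsilon$ for all $x\in\mathcal P(H'+\sigma P')$ and all $\sigma\in[0,1]$. By parametric transversality, we may arrange that $H'+\sigma P'$ is nondegenerate for almost every $\sigma$.

Near such a parameter, the spectra form countably many smooth graphs over $\sigma$, with slopes $\int P'(t,x(t))\,dt$. By nondegenerate spectrality [U1], the graph of the Lipschitz function $\sigma\mapsto\rho(H'+\sigma P';a)$ lies in their union. Two Lipschitz functions have the same derivative almost everywhere on the set where they agree. Hence $|\rho(H'+P';a)-\rho(H';a)|\le\varepsilon$. Now pass to the limit. ∎

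Fix $g_1,g_2\in(0,1)$ and $g_3=1$, linearly independent over $\mathbb Q$, and put $g=(g_1,g_2,g_3)$. Let $X_j=S^2\times S^2$, with factors of areas $1+g_j$ and $1$. Put $X=X_1\times X_2\times X_3$. Its period group is $G=\sum\mathbb Zg_j$.

We will take $M=X\times T^d\times T^d$ with the form $\omega_X+\sum dy_i\wedge d\eta_i$, and use Hamiltonians $H(t,x,y)$ independent of $\eta$. Along their flows $y$ is constant and $\dot\eta=\pm\partial_yH$. So the contractible orbits project onto the *critical pairs* $(x,y)$, defined by
$$x\in\mathcal P(H(\cdot,\cdot,y)),\qquad\int_0^1d_yH(t,x(t),y)\,dt=0.$$
Modulo $G$, the action of such an orbit is the action of $x$ for $H(\cdot,\cdot,y)$. These conditions do not depend on the coordinates used for $y$.

### 6.2. A walk whose limits avoid $G$

**Lemma 6.2.** *There is a nearest-neighbour path $n_0=0,n_1,n_2,\dots$ in $\mathbb Z^3$ such that the numbers $v_l=-\langle g,n_l\rangle$ lie in $[-2,2]$ and have no subsequential limit in $G$.*

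*Proof.* The map $\psi:\mathbb Z^2\to\mathbb R/\mathbb Z$ given by $\psi(m)=m_1g_1+m_2g_2$ is injective, with image $G/\mathbb Z$. Enumerate the image as $c_1,c_2,\dots$, and put
$$B_i=\{m:0<\operatorname{dist}(\psi(m),c_i)<\varepsilon_i\}.$$
Choose $\varepsilon_i>0$ so small that the points of $B_i$ have sup-distance greater than $2^i$ from one another and from $0$.

Call a set *∗-connected* if it is connected by steps of sup-length one. We claim that every ∗-connected subset of $B_1\cup\dots\cup B_i$ has diameter at most $2^i-2$. This is clear for $i=1$. Inductively, such a set contains at most one point of $B_i$, because two successive points of $B_i$ on a connecting path would be within $2^{i-1}$ of each other. If it contains one, all its other points are within $2^{i-1}-1$ of that point. The claim follows.

Consequently no ∗-circuit in $\bigcup B_i$ surrounds $0$. Indeed, take the least $i$ for which it lies in $B_1\cup\dots\cup B_i$. It contains a point farther than $2^i$ from $0$, but has diameter less than $2^i$.

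By planar duality, the complement of $\bigcup B_i$ contains an infinite self-avoiding nearest-neighbour path from $0$. The $\psi$-image of this path hits each $c_i$ at most once, and otherwise stays at least $\varepsilon_i$ away from it. Lift the path to $\mathbb Z^3$, inserting at most one step in the third coordinate after each step so as to return $\langle g,n\rangle$ to $[0,1)$. ∎

### 6.3. An infinite path of flat critical points

There is a $C^k$ function $W$ on a torus $T^m$ with the following property. For each $v\in[-2,2]$ there is a point $p_v$ with
$$W(p_v)=v,\qquad dW(p_v)=0,\qquad d^2W(p_v)=0.$$

To construct it, fix an integer $N>3^k$. On the middle-thirds Cantor set define
$$W_0\Big(\sum2\epsilon_i3^{-i}\Big)=\sum\epsilon_iN^{-i},\qquad\epsilon_i\in\{0,1\}.$$
Interpolate across each gap by a rescaled copy of one smooth step function that is constant near its ends. The steps of generation $i$ together have $C^k$-norm $O((3^k/N)^i)$. Thus $W_0$ is $C^k$, and its derivatives up to order $k$ vanish on the Cantor set. Extend it to a circle.

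By base $N$ expansion, every number in $[0,1]$ is a sum of $N-1$ values of $W_0$ on the Cantor set. So $W=4\sum_{i=1}^{N-1}W_0(p_i)-2$ has the required property. Translate so that $p_0=0$. This function is the only nonsmooth ingredient of the construction.

Choose a smooth 1-periodic function $\lambda:\mathbb R\to[0,1]$ that equals $0$ near $\mathbb Z$ and $1$ near $\frac12+\mathbb Z$. Define a smooth function $\xi$ by
$$\xi=0\text{ on }[0,\tfrac12],\qquad\xi=1-\lambda\text{ on }[\tfrac12,1],\qquad\xi(t+1)=\xi(t)+1.$$
Let $Z=T^3\times T^m\times T^m$, with points $z=(b,p,q)$. With $\bar\lambda(b)=\sum_j\lambda(b_j)$, put
$$c(z)=(1-\bar\lambda(b))W(p)+\bar\lambda(b)W(q),\qquad s(z)=\sum_jg_j\xi(b_j)+c(z).$$
The function $c$ is defined on $Z$. The function $s$ is defined on the cover where $b\in\mathbb R^3$, and modulo $G$ on $Z$.

**Lemma 6.3.** *There is a smooth path $\zeta:(-\infty,3)\to Z$, equal to $0$ on $(-\infty,2]$, such that $s$, $ds$ and $d^2s$ vanish along its lift from $0$. Every limit point $z$ of $\zeta(\tau)$ as $\tau\to3$ satisfies $s(z)\notin G$.*

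*Proof.* Consider a lattice edge $b=n+te_j$. Suppose that $v=-\langle g,n\rangle$ and $v'=v-g_j$ lie in $[-2,2]$. Near the first and second halves of the edge, respectively,
$$s=(1-\lambda(t))(W(p)-v)+\lambda(t)(W(q)-v),$$
$$s=(1-\lambda(t))(W(p)-v')+\lambda(t)(W(q)-v).$$
Start at $(n,p_v,q)$, with $q$ arbitrary, and make the following moves in order:

1. Move $q$ to $p_v$.
2. Move $t$ from $0$ to $\frac12$.
3. Move $p$ to $p_{v'}$.
4. Move $t$ to $1$.
5. Move $q$ anywhere.

The two formulas show that the 2-jet of $s$ vanishes throughout. Concatenate these paths, or their reverses, along the walk of Lemma 6.2. Parametrize the result smoothly by $[2,3)$, pausing at the corners.

Let $\tilde\zeta$ be the lifted path, and suppose $\zeta(\tau_i)\to z$ with $\tau_i\to3$. Choose $m_i\in\mathbb Z^3$ such that $\tilde\zeta(\tau_i)-m_i$ converges to a lift $\tilde z$ of $z$. Then $s(\tilde z)=-\lim\langle g,m_i\rangle$. The $m_i$ lie within bounded distance of vertices $n_{l_i}$ with $l_i\to\infty$. So $s(\tilde z)$ is congruent modulo $G$ to a subsequential limit of $(v_l)$, and is not in $G$. ∎

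### 6.4. Realizing $s$ as an action

Choose $C^2$-small perfect Morse functions $h_j\ge0$ on $X_j$, with $h_j$ vanishing only at a point $o_j$. Put $h=\sum h_j$ and $o=(o_1,o_2,o_3)$. Let $Q$ be a positive multiple of $\sum_i(1-\cos2\pi z_i)$ on $Z$. After scaling $h$ and $Q$ by a common generic factor, no nonzero critical value of $h+Q$ lies in $G$.

**Lemma 6.4.** *There are smooth families, indexed by $b\in T^3$, of Hamiltonians $K_b$ on $X$ and nondegenerate orbits $\gamma_b\in\mathcal P(K_b)$ with the following properties. Near $b=0$ we have $K_b=h$ and $\gamma_b=o$. With the capping continued from the constant one, the action of $\gamma_b$ is $\sum_jg_j\xi(b_j)$.*

*Proof.* It suffices to treat one factor $X_j$, with $b\in S^1$. The difference of the two sphere classes has area $g_j$ and Chern number zero. Represent it by a smooth map $(b,t)\mapsto\gamma_b(t)$ of the torus that equals $o_j$ on $\{b=0\}\cup\{t=0\}$.

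The pullback of $TX_j$ is symplectically trivial. After a gauge transformation depending only on $t$ and a reparametrization of $b$, the map and its trivialization are constant near $b=0$. The parametric Darboux theorem gives symplectic embeddings $\Psi_{b,t}$ of a small ball about $o_j$ into $X_j$. They are periodic in $b$ and $t$, send $o_j$ to $\gamma_b(t)$, and equal the inclusion near $b=0$.

Near $\gamma_b(t)$, the local isotopy $\Psi_{b,t}\circ\phi_{h_j}^t\circ\Psi_{b,0}^{-1}$ is generated by a periodic Hamiltonian, which we normalize to vanish at $\gamma_b(t)$. Interpolate this Hamiltonian with $h_j$ using a cutoff. The orbit $\gamma_b$ is nondegenerate, because its return map is conjugate to that of $h_j$ at $o_j$.

With the appropriate orientation of the torus, the action increases by $g_j$ when $b$ increases by $1$. It therefore differs from $g_j\xi(b)$ by a periodic function vanishing near $0$. Subtract this function from the Hamiltonian. ∎

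Choose a smooth function $\theta(\tau)$ equal to $0$ for $\tau\le1$ and to $1$ for $\tau\ge2$. Define
$$L(t,x,z,\tau)=h(x)+\theta(\tau)\big(K_b(t,x)+c(z)-h(x)\big)+e(\tau)Q(z-\zeta(\tau)).$$
Here $e=1$ for $\tau\le2$ and $e>0$ for $\tau<3$. We choose $e$ to decay so rapidly at $3$ that the last term extends smoothly by zero to $\tau\ge3$. A partition of unity on $(-\infty,3)$ with sufficiently small coefficients provides such an $e$. Then $L$ is $C^k$, and $L=h+Q$ for $\tau\le1$.

For $\tau<3$, the *reference pair* is $(\gamma_b,z)$ with $z=(b,p,q)=\zeta(\tau)$. For $z$ near $\zeta(\tau)$, the loop $\gamma_b$ is a nondegenerate orbit of $L(\cdot,\cdot,z,\tau)$ with action
$$S(z,\tau)=\theta(\tau)s(z)+e(\tau)Q(z-\zeta(\tau)).$$
Here we use the branch of $s$ that vanishes along the path. At $(\zeta(\tau),\tau)$ we have $dS=0$, and the $z$-Hessian of $S$ is positive definite. By the first variation formula, $dS=\int d_{(z,\tau)}L\,dt$ along $\gamma_b$. So the reference pair is a nondegenerate solution of the critical-pair equations in $(x,z)$, and
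$$\int_0^1\partial_\tau L\,dt=0\quad\text{along the reference pair.}\tag{6.1}$$

Let $E\subset S^1\times X\times Z\times\mathbb R$ be the closure of the set of points $(t,x(t),z,\tau)$, where $(x,z)$ is the reference pair at $\tau<3$. Choose a smooth function $U_0\ge0$ with zero set exactly $E$, equal to $h+Q$ for $\tau\le1$. Put $U=\theta_0(\tau)U_0$, where $\theta_0$ is smooth and nondecreasing and vanishes exactly for $\tau\le0$.

**Lemma 6.5.** *There is a positive continuous function $\bar\alpha$ on $[1,3)$ with the following property. Fix $\tau\in[1,3)$ and $u\in\mathbb R$. If $(x,z)$ is a critical pair of $L+uU$ and $3u^2+\int U\,dt\le\bar\alpha(\tau)$, then $(x,z)$ is the reference pair.*

*Proof.* Since $dU=0$ on $E$, the reference pair is critical for every $u$. The critical-pair equations are $C^1$ equations in $(x(0),z)$, with parameters $(\tau,u)$. By nondegeneracy and the implicit function theorem, the reference pair is the only nearby solution for small $u$, locally uniformly in $\tau$.

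Now take critical pairs with $\tau_i\to\tau\in[1,3)$ and $3u_i^2+\int U\,dt\to0$. By Arzelà–Ascoli, a subsequence converges to a pair along which $U=0$, which is the reference pair. So the members of this subsequence are eventually reference pairs. Hence a positive constant works on each compact subinterval of $[1,3)$, and $\bar\alpha$ exists. ∎

Choose a smooth function $\alpha$ on $\mathbb R$ such that
$$\alpha=-\tau\ \ (\tau\le-1),\qquad\alpha'<0\ \ (\tau<3),\qquad\alpha\le\bar\alpha\ \ (1\le\tau<3),\qquad\alpha=0\ \ (\tau\ge3).$$

### 6.5. The Hamiltonian

Take smooth cutoffs $\chi_1(\tau)$ and $\chi_2(u)$ with values in $[0,1]$. Require $\chi_1=1$ for $\tau\le4$ and $\chi_1=0$ for $\tau\ge5$. Require $\chi_2=1$ for $|u|\le R$, $\chi_2=0$ for $|u|\ge2R$, and $|\chi_2'|\le2/R$. Put
$$P_1=\chi_1\chi_2\,(L-h-Q+uU),\qquad P_2=-\chi_1\chi_2\,u\,(\alpha+\tau).$$
Both are supported where $(\tau,u)$ lies in the box $\mathcal B=[-1,5]\times[-2R,2R]$. Their $u$-derivatives are bounded by a constant $C$ independent of $R\ge1$. Fix $R\geq 1$ with $3R^2>1+2C$.

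Take a perfect Morse function $F$ on $T^2$ with distinct critical values and a saddle at level $0$. The Morse lemma gives coordinates near this saddle in which $F=u\tau'$. Substituting $\tau=\tau'-u^2$ gives
$$F=u\tau+u^3.$$
After multiplying $F$ by a large constant, we can choose such a chart containing $\mathcal B$. Take the constant generic, so that the point $(o,0,\text{saddle})$ is the only critical point of
$$H_0=h+Q+F$$
whose value lies in $G$.

Let the $y$-torus be $T^d=Z\times T^2$. Extend $P_1$ and $P_2$ by zero outside the chart, and define the $C^k$ Hamiltonian
$$H=H_0+P_1+P_2.$$

**Step 1: some nonzero homogeneous class $a$ has $\rho(H_0;a)=0$.** Consider
$$H_n=H_0+\tfrac1n\sum_i(1-\cos2\pi\eta_i).$$
Along a contractible orbit, Wirtinger's inequality gives $\|\dot y\|_{L^2}\le\frac{C'}n\|\dot\eta\|_{L^2}$ and $\|\dot\eta\|_{L^2}\le C'\|\dot y\|_{L^2}$. Since $h$ is $C^2$-small, all contractible orbits are constant for large $n$. The same estimate for the linearized equation shows that they are nondegenerate. As $H_n$ is a perfect Morse function, their number is $\dim_\Lambda QH(M)$. The Floer differential therefore vanishes.

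Apply §5 to the smooth Hamiltonian $H_0$ and this sequence. The constant orbit at $(o,0,\text{saddle},\eta=0)$ has a weight in $G$ that is independent of $n$. By Proposition 4.2(4), the complex $D$ has zero differential and a basis element of that weight. Multiplying this element by a suitable power of $T$ gives $a$.

**Step 2: $\rho(H;a)=0$.** Consider $H_0+\sigma_1P_1+\sigma_2P_2$ with $\sigma_1,\sigma_2\in[0,1]$. By the choice of $R$, its $u$-derivative is positive on $\mathcal B\cap\{|u|\ge R\}$. So every critical pair over $\mathcal B$ has $|u|<R$. There the $u$-equation is
$$3u^2+\sigma_1\chi_1\int U\,dt+(1-\sigma_2\chi_1)\tau-\sigma_2\chi_1\alpha=0.\tag{6.2}$$

First let $\sigma_2=0$. Then (6.2) forces $\tau\le0$, where $P_1=0$. Lemma 6.1 gives $\rho(H_0+P_1;a)=0$.

Next let $\sigma_1=1$ and $\sigma_2=\sigma$. For $\tau>3$ we have $U>0$ and $\alpha=0$, so (6.2) has no solution. For $\tau\le3$ the Hamiltonian is
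$$L+u(U-\alpha_\sigma)+u^3,\qquad\alpha_\sigma=\sigma\alpha-(1-\sigma)\tau.$$
Note that $\alpha_\sigma'<0$ for $\tau<3$, and that $\alpha_\sigma\le\alpha$ for $\tau\ge0$. The $u$-equation and the $\tau$-equation are
$$3u^2+\int U\,dt=\alpha_\sigma(\tau),\tag{6.3}$$
$$\int\partial_\tau L\,dt+u\Big(\int\partial_\tau U\,dt-\alpha_\sigma'(\tau)\Big)=0.\tag{6.4}$$
They force $u=0$ in each of the three remaining cases.

- If $\tau\le1$, then $\partial_\tau L=0$ and $\partial_\tau U\ge0$, so (6.4) gives $u=0$.
- If $1\le\tau<3$, then (6.3) and Lemma 6.5 show that $(x,z)$ is the reference pair. By (6.1), and since $dU=0$ on $E$, equation (6.4) becomes $u\alpha_\sigma'=0$.
- If $\tau=3$, then $\alpha_\sigma\le0$, so (6.3) gives $u=0$.

Hence $P_2$ vanishes along every critical pair. Lemma 6.1 gives $\rho(H;a)=0$.

**Step 3: $\operatorname{Spec}(H)\cap G=\varnothing$.** The critical pairs outside $\mathcal B$ are critical points of $H_0$ lying over the other three critical points of $F$. By construction, their actions are not in $G$.

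Over $\mathcal B$, Step 2 with $\sigma=1$ shows that $u=0$, $\tau\le3$ and $\int U\,dt=\alpha(\tau)$.

- If $\tau\le1$, then $(x,z)$ is a critical point of $h+Q$ with $U=\alpha>0$. It is not the minimum, so its action is not in $G$.
- If $1\le\tau<3$, then $(x,z)$ would be the reference pair. But there $U=0<\alpha$, so this case does not occur.
- If $\tau=3$, then $U=0$ along the pair. So $z$ is a limit point of $\zeta(\tau)$ as $\tau\to3$, and $x=\gamma_b$. The action is $s(z)$ modulo $G$, which is not in $G$ by Lemma 6.3.

Therefore $\rho(H;a)=0\notin\operatorname{Spec}(H)$. ∎

## References

[BX] S. Bai, G. Xu, *Integral Hamiltonian Floer theory: Foundations*, arXiv:2606.15847.

[FKLZ] M. Farber, T. Kappeler, J. Latschev, E. Zehnder, *Smooth Lyapunov 1-forms*, arXiv:math/0304137.

[FS] M. Farber, D. Schütz, *Closed 1-forms in topology and dynamics*, arXiv:0807.3240.

[FX] D.-J. Feng, Y. Xiong, *Affine embeddings of Cantor sets and dimension of αβ-sets*, arXiv:1609.05784.

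[GG] V. Ginzburg, B. Gürel, *Hyperbolic fixed points and periodic orbits of Hamiltonian diffeomorphisms*, Duke Math. J. 163 (2014).

[HS] H. Hofer, D. Salamon, *Floer homology and Novikov rings*, in The Floer Memorial Volume, Birkhäuser, 1995.

[K] Y. Katznelson, *On αβ-sets*, Israel J. Math. 33 (1979).

[O1] Y.-G. Oh, *Construction of spectral invariants of Hamiltonian paths on closed symplectic manifolds*, arXiv:math/0405064.

[O2] Y.-G. Oh, *Floer mini-max theory, the Cerf diagram, and the spectral invariants*, arXiv:math/0406449.

[OF] Y.-G. Oh, K. Fukaya, *Floer homology in symplectic geometry and in mirror symmetry*, Proc. ICM 2006; arXiv:math/0601568.

[P] J. Pardon, *An algebraic approach to virtual fundamental cycles on moduli spaces of pseudo-holomorphic curves*, Geom. Topol. 20 (2016).

[Sc] M. Schwarz, *On the action spectrum for closed symplectically aspherical manifolds*, Pacific J. Math. 193 (2000).

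[Sh] E. Shelukhin, *On the Hofer–Zehnder conjecture*, Ann. of Math. 195 (2022).

[U1] M. Usher, *Spectral numbers in Floer theories*, Compos. Math. 144 (2008).

[U2] M. Usher, *Hofer's metrics and boundary depth*, Ann. Sci. Éc. Norm. Supér. 46 (2013).

[UZ] M. Usher, J. Zhang, *Persistent homology and Floer–Novikov theory*, Geom. Topol. 20 (2016).

[W] H. Whitney, *A function not constant on a connected set of critical points*, Duke Math. J. 1 (1935).

[Y] Y. Yomdin, *The geometry of critical and near-critical values of differentiable mappings*, Math. Ann. 264 (1983).
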